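# Almost sure well-posedness for quasilinear hyperbolic equations below the deterministic threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Gaussian initial data lower the regularity needed to solve quasilinear hyperbolic equations. For symmetrizable systems on $\mathbb T^d$, including compressible Euler, the classical condition $s>1+d/2$ becomes $s>1+d/4$. For quasilinear wave equations we go below the sharp Smith–Tataru exponents. For semilinear systems with general dispersion we reach every positive regularity, in every dimension. In particular, Bringmann's condition $s\ge 1.984$ for $\Box u=|\nabla u|^2$ becomes $s>1$.

## 1. Results

Throughout, $(g_k)_{k\in\mathbb Z^d}$ are independent standard complex Gaussian vectors of a fixed finite dimension. The letters $K,L,N$ denote dyadic integers, and $\partial=(\nabla,\partial_t)$.

### 1.1 Quasilinear equations

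On $\mathbb T^d$, with $d\ge2$ and repeated indices summed, consider
$$\partial_tu+A^j(u)\partial_ju=B(u),\tag{S}$$
$$\partial_t^2u=2b^j(u)\partial_j\partial_tu+a^{ij}(u)\partial_i\partial_ju+Q(u,\partial u).\tag{W}$$
The unknown takes values in an open set $\mathcal O\subset\mathbb R^n$, and all coefficients are smooth. In (S) there is a smooth symmetric positive definite matrix $\Sigma(u)$ such that every $\Sigma A^j$ is symmetric. In (W), $a^{ij}$ and $b^j$ are scalars and $(a^{ij})$ is symmetric positive definite.

Write $\mathcal H^\sigma=H^\sigma$ for (S) and $\mathcal H^\sigma=H^\sigma\times H^{\sigma-1}$ for (W).

**Previous results.**

- General systems (S) are locally well-posed for $s>1+d/2$ [Ka, Ma].
- For three-dimensional compressible Euler one can take $s>2$ if the vorticity has extra regularity [Wa, DLMS].
- For (W) with $Q$ quadratic in $\partial u$, Smith and Tataru [ST] proved well-posedness for $s>7/4$ when $d=2$, and for $s>(d+1)/2$ when $d=3,4,5$. These exponents cannot be lowered for $d=3$ [Li] or $d=2$ [Ohl].

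Since [Bo1, BT], random data have been used to cross such thresholds for semilinear equations. To my knowledge, it has been open whether this is possible for hyperbolic equations whose principal part depends on the solution. The closest works [Br, CGI] use quasilinear iteration schemes, but their principal parts have constant coefficients.

We take data
$$f=f_*+\operatorname{Re}\sum_{k}c_kg_ke^{ik\cdot x},\tag{1.1}$$
where $f_*$ is smooth and deterministic and the $c_k$ are complex matrices. For (S), assume $|c_k|\lesssim\langle k\rangle^{-s-d/2}$. For (W), $f=(u,\partial_tu)|_{t=0}$ and $c_k=(c_k^0,c_k^1)$, and we assume $|c^0_k|+\langle k\rangle^{-1}|c^1_k|\lesssim\langle k\rangle^{-s-d/2}$. This includes the standard Gaussian measures, whose samples lie in $\mathcal H^\sigma$ exactly when $\sigma<s$.

Let $f_N$ be the Fourier truncation of $f$ to $|k|\le N$, and let $u_N$ be the smooth solution with datum $f_N$.

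**Theorem 1.** *Assume*
$$s>1+\frac d4\ \text{ for (S)},\qquad s>1+\max\Big(\frac d4,\frac{d+2}6\Big)\ \text{ for (W)}.$$
*Almost surely on the event that the prescribed value $u(0)$ maps $\mathbb T^d$ into $\mathcal O$, there is $T>0$ with the following properties.*

1. *For all large $N$, $u_N$ exists on $[0,T]$.*
2. *The $u_N$ converge to a solution with datum $f$, in $C^1([0,T]\times\mathbb T^d)$ and in $C([0,T];\mathcal H^\sigma)$ for every $\sigma<s$.*
3. *The solution is unique in the class $C([0,T];\mathcal Y)$ defined in §2. For (S), this is the class of all $C^1$ solutions.*

| Equation | Deterministic | Theorem 1 |
|---|---|---|
| (S) | $s>1+d/2$ | $s>1+d/4$ |
| Compressible Euler, $d=3$ | $s>2$, smoother vorticity | $s>7/4$, no extra condition on vorticity |
| (W), $d=2$ | $s>7/4$ (sharp) | $s>5/3$ |
| (W), $d=3$ | $s>2$ (sharp) | $s>11/6$ |
| (W), $d=4$ | $s>5/2$ | $s>2$ |
| (W), $d=5$ | $s>3$ | $s>9/4$ |

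For $d\ge5$ the range for (W) extends below the scaling exponent $d/2$. If $a$ and $b$ also depend on $\partial u$, then $(u,\partial u)$ solves a system (S), so the theorem applies for $s>2+d/4$.

The data are Hölder continuous of every order below $s$. For $d\geq 3$ this alone does not explain the result, since even the free wave flow loses $(d-1)/2$ derivatives in Hölder spaces.

### 1.2 Semilinear equations

Let $M=\mathbb R^d$ or $\mathbb T^d$, with $d\ge1$, and consider
$$\partial_tu=\mathcal Lu+F(u),\qquad u(t):M\to\mathbb R^n.\tag{1.2}$$
Here $F$ is smooth with $F(0)=0$. The Fourier multiplier $\mathcal L$ preserves real functions and has a skew-Hermitian symbol of at most polynomial growth. The data are
$$f=\operatorname{Re}\sum_k\phi_kg_k,\qquad \operatorname{supp}\widehat{\phi_k}\subset B(k,C_0),\qquad\sum_k\langle k\rangle^{2s}\|\phi_k\|_2^2<\infty,\tag{1.3}$$
with matrix-valued $\phi_k$. This covers the real or complex Gaussian Wiener randomization of any function in $H^s(\mathbb R^d)$.

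**Theorem 2.** *Let $s>0$. Almost surely there is $T>0$ such that (1.2)–(1.3) has a solution in $C([0,T];H^s\cap C^\sigma)$ for all $0\le\sigma<s$. It is the limit in these spaces of the smooth solutions obtained by restricting (1.3) to $|k|\le N$. It is the only mild solution in $L^\infty([0,T];L^2\cap L^\infty)$.*

The range is optimal for this class of equations. For $s=0$ a Gaussian Fourier series can be almost surely unbounded, and then $\partial_tu=u^3$ blows up instantly.

**Derivative wave equations.** Chanillo, Czubak, Mendelson, Nahmod and Staffilani [CCMNS] bounded the Picard iterates of $\Box u=(\partial u)^2$ for randomized $H^1\times L^2$ data, leaving existence open. Bringmann [Br] constructed solutions on $\mathbb R^3$ for $s\ge1.984$.

Theorem 2 solves $\partial_t^2u-\Delta u=Q(u,\partial u)$ for **every $s>1$**, every $d$, and every smooth $Q$ with $Q(0)=0$. To see this, use the unknown $(u,p,w)=(u,\nabla u,\partial_tu)$, with $\mathcal L(u,p,w)=(0,\nabla w,\operatorname{div}p)$ and $F=(w,0,Q)$.

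**NLS on $\mathbb R^d$.** For the cubic equation with Wiener randomization and $d\ge3$, the best result I know is $s>\max(\frac{d-3}4,\frac{d-4}2)$, due to Casteras, Földes and Uraltsev [CFU], following [BOP]. Lower exponents were known for finer randomizations [Sp, SSW]. Theorem 2 gives **every $s>0$**, in every dimension and for every odd power.

**Convergence to the data.** The solution converges uniformly to $f$ as $t\to0$. As a by-product, this gives the pointwise convergence for all odd powers conjectured in [EM].

I do not claim that the exponents in Theorem 1 are optimal. The endpoints $s=1$ and $s=0$ in the two applications above, and non-Gaussian randomizations, are not treated.

### 1.3 Method and credit

The proof of Theorem 1 resembles the scheme of Eceizabarrena and Merino [EM], built on Bourgain's decomposition [Bo1]. They compare frequency-truncated flows in a maximal norm. The Gaussian part is controlled in $L^\infty_{t,x}$ by large deviations, and the remainder is smooth enough to lie above the deterministic threshold. We work in the norm that governs breakdown of smooth solutions.

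For a quasilinear equation, subtracting a free evolution gives no smoothing. We instead evolve each dyadic shell by the linearization around the solution generated by the lower shells. This use of independence comes from [Br, DNY2]. In place of the random tensor bounds in [EM], we use the operator bound given by the energy inequality. Related uses of $L^2$ bounds go back to [Bo2].

For Theorem 2 we condition on frequencies below $N^\delta$ and expand to high order, as in [DNY1]. A symmetry argument and an anti-concentration inequality replace lattice counting.

We use the Sobolev, Moser, Kato–Ponce and interpolation inequalities [Ta], including
$$\|h\|_{C^j}\lesssim\|h\|_\infty^{1-j/m}\|h\|_{C^m}^{j/m},\qquad \|h\|_\infty\lesssim\|h\|_2^{1/2}\|h\|_{H^d}^{1/2}.\tag{1.4}$$
We also use two dimension-free facts about a real polynomial $P\not\equiv 0$ of degree at most $J$ in standard Gaussian variables:
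$$\|P\|_{L^q}\le q^{J/2}\|P\|_{L^2}\quad(q\ge2),\tag{1.5}$$
$$\mathbb P(|P|\le\lambda)\le C_J\big(\lambda/\mathbb E|P|\big)^{1/J}\quad(\lambda>0).\tag{1.6}$$
These are hypercontractivity [Ja] and the Carbery–Wright inequality [CW]. By Minkowski's inequality, (1.5) also holds for vector-valued $P$.

## 2. Proof of Theorem 1

We treat both equations together, with the following notation.

| | $u[t]$ | $\ell$ | $\rho$ | Norm of $u[t]$ in $\mathcal Y$ |
|---|---|---|---|---|
| (S) | $u(t)$ | $1$ | $0$ | $C^1$ norm of $u(t)$ |
| (W) | $(u,\partial_tu)(t)$ | $2$ | $\min(1,\frac{d+2}6)$ | $Y$ norm of $(u,\partial u)(t)$ |

Here $Y=C^0\cap H^{\rho,d/\rho}$, where $H^{\rho,p}$ is the Bessel potential space. In both cases $\mathcal H^\sigma\subset\mathcal Y$ for $\sigma>1+d/2$. The hypothesis on $s$ gives
$$s>1+\rho,\qquad\sigma_*:=2s+\rho-\ell>\max\Big(s,\,1+\frac d2\Big).\tag{2.1}$$

In case (W) we have $1/2<\rho<d/2$. The space $Y$ is an algebra, and composition with smooth functions preserves its bounded sets. The Kato–Ponce inequality and the embedding $H^\rho\subset L^{2d/(d-2\rho)}$ show that elements of $Y$ multiply $H^\rho$. By duality and interpolation,
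$$\|\varphi z\|_{H^\tau}\lesssim\|\varphi\|_Y\|z\|_{H^\tau},\qquad|\tau|\le\rho.\tag{2.2}$$
This range includes $\tau=\rho-1$.

Fix a compact set $\mathcal K\subset\mathcal O$ and $R\geq1$. For $T\le1$, call $u$ *admissible on $[0,T]$* if it takes values in $\mathcal K$ and $u[\cdot]$ has norm at most $R$ in $C([0,T];\mathcal Y)$. Constants may depend on $\mathcal K$ and $R$. A bound $\lesssim N^{a+}$ means $\le C_\varepsilon N^{a+\varepsilon}$ for every $\varepsilon>0$.

By classical theory [Ma, Ta], a smooth solution continues as long as it remains admissible, and satisfies
$$\|u[t]\|_{\mathcal H^m}\lesssim_m1+\|u[0]\|_{\mathcal H^m},\qquad m=1,2,\dots\tag{2.3}$$
For (W), this is the Moser energy estimate for $U=(u,\partial u)$. It needs only $\|U\|_\infty$, because the first derivatives of $a(u)$ and $b(u)$ are smooth functions of $U$.

### 2.1 Deterministic estimates

**Lemma 1.** *Let $u$ be an admissible solution.*

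(a) *Solutions $v$ of the equation linearized at $u$ satisfy $\|v[t]\|_{\mathcal H^\rho}\lesssim\|v[0]\|_{\mathcal H^\rho}$.*

(b) *Let $\tilde u$ be admissible, have the same datum as $u$, and solve the equation up to an additive error $E$. Then $\|(u-\tilde u)[t]\|_{\mathcal H^\rho}\lesssim\|E\|_{L^\infty_tL^2_x}$.*

*Proof.* Let $z=v$ and $E=0$ in (a), and let $z=u-\tilde u$ in (b). Cut off the coefficients outside a neighbourhood of $\mathcal K$, so that the mean value formula applies to their differences.

For (S),
$$|\partial_tz+A^j(u)\partial_jz|\lesssim|z|+|E|.$$
The matrices $\Sigma(u)$ and $\Sigma(u)A^j(u)$ are uniformly Lipschitz in $(t,x)$. Apply Gronwall's inequality to $\int\Sigma(u)z\cdot z$.

For (W),
$$\partial_t^2z=2b^j(u)\partial_j\partial_tz+a^{ij}(u)\partial_i\partial_jz+G_0-E,$$
where $G_0$ is a sum of terms $\varphi z$, $\varphi\,\partial z$ and $\varphi z\nabla\psi$, with $\varphi,\psi$ bounded in $Y$. Since $z\nabla\psi=\nabla(z\psi)-\psi\nabla z$, (2.2) gives $\|G_0\|_{H^{\rho-1}}\lesssim\|z[t]\|_{\mathcal H^\rho}$.

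Thus $Z=\partial z$ solves
$$\partial_tZ+\partial_j(\mathcal A^j(u)Z)=G,\qquad\|G\|_{H^{\rho-1}}\lesssim\|z[t]\|_{\mathcal H^\rho}+\|E\|_2.$$
We have included $(\partial_j\mathcal A^j)Z$ in $G$, using (2.2) again. The $\mathcal A^j(u)$ are Lipschitz and are symmetrized by $\operatorname{diag}(a(u),1)$.

The adjoint system $\partial_t\Psi+(\mathcal A^j)^T\partial_j\Psi=0$ is symmetrized by the inverse matrix. Its propagator is therefore bounded on $L^2$, and on $H^1$ after differentiating once. By interpolation and duality, the propagator for $Z$ is bounded on $H^{\rho-1}$.

Finally, $\|z\|_{H^\rho}\lesssim\|\nabla z\|_{H^{\rho-1}}+\|z\|_{H^{\rho-1}}$, and the last term is controlled by integrating $\partial_tz$. Duhamel's formula and Gronwall's inequality finish the proof. ∎

Part (b) with $E=0$ proves the uniqueness in Theorem 1.

**Lemma 2.** *Let $u$ be a smooth admissible solution and let $v$ solve the linearized equation. If $u[0]$ and $v[0]$ have Fourier support in $|k|\le N$, then*
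$$\|v[t]\|_{\mathcal H^\sigma}\lesssim N^{\sigma-\rho+}\|v[0]\|_{\mathcal H^\rho}\qquad(\sigma\ge\rho).$$

*Proof.* Fix $\varepsilon>0$ and let $\Lambda=N^{1+\varepsilon}$. By (2.3), $\|u[t]\|_{\mathcal H^m}\lesssim_mN^m$. Interpolating with the Lipschitz bound by (1.4), with $m$ large, gives
$$\|\nabla^j\partial u\|_\infty\lesssim_{j,\varepsilon}\Lambda^j\qquad(j\ge0).\tag{2.4}$$

Put $V=v$ for (S) and $V=(v,\partial v)$ for (W). Then $V$ solves a symmetrizable system
$$\partial_tV+\mathcal A^j\partial_jV=CV+C'v,$$
with $C'=0$ in case (S). By (2.4),
$$\|\nabla^{j+1}\mathcal A\|_\infty+\|\nabla^jC\|_\infty\lesssim\Lambda^j,\qquad\|\nabla^jC'\|_\infty\lesssim\Lambda^{j+1}.$$

Let $\mathcal N_m=\sum_{j\le m}\Lambda^{-j}\|\nabla^jV\|_2$, and apply $\Lambda^{-j}\nabla^j$ to the system. The commutators with $\mathcal A$ and the terms from $CV$ are $O(\mathcal N_m)$ in $L^2$.

In case (W), the terms from $C'v$ are bounded by $\Lambda^{1-i}\|\nabla^iv\|_2$ with $0\le i\le j$. For $i\ge1$ this is $O(\mathcal N_m)$, since $\nabla v$ is a component of $V$. For $i=0$ it is $O(\Lambda\|v[0]\|_{\mathcal H^\rho})$ by Lemma 1.

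Since $\mathcal N_m(0)\lesssim N\|v[0]\|_{\mathcal H^\rho}$, the energy inequality gives $\mathcal N_m(t)\lesssim\Lambda\|v[0]\|_{\mathcal H^\rho}$. Hence
$$\|v[t]\|_{\mathcal H^m}\lesssim\Lambda^{m+1}\|v[0]\|_{\mathcal H^\rho}.$$
Interpolation with Lemma 1(a) bounds the $\mathcal H^\sigma$ norm with the factor $\Lambda^{(m+1)(\sigma-\rho)/(m-\rho)}$. Take $m$ large and $\varepsilon$ small. ∎

### 2.2 The Gaussian part and the smoother remainder

Let $T_N$ be the supremum of the times $T\in(0,1]$ for which $u_N$ exists and is admissible on $[0,T]$. If there is no such time, put $T_N=0$; statements about $[0,T_N]$ are then void.

On $[0,T_{N/2}]$, let $v_N$ solve the equation linearized at $u_{N/2}$, with datum $f_N-f_{N/2}$. On $I_N=[0,\min(T_N,T_{N/2})]$, define $r_N$ by
$$u_N=u_{N/2}+v_N+r_N.$$
In the conclusions of the next two lemmas, constants may depend on the sample but not on $N$.

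**Lemma 3.** *Almost surely, for every $j\ge0$ and uniformly on $[0,T_{N/2}]$,*
$$\|\nabla^jv_N\|_\infty\lesssim N^{j-s+},$$
*and in case (W) also $\|\nabla^j\partial_tv_N\|_\infty\lesssim N^{j+1-s+}$.*

*Proof.* By Lemma 2, the contribution of $f_*$ decays faster than any power of $N$, so we discard it.

Condition on $(g_k)_{|k|\le N/2}$. This fixes $u_{N/2}$ and $T_{N/2}$, and $v_N$ becomes a real-linear function of $g=(g_k)_{N/2<|k|\le N}$.

By orthogonality of the Fourier modes, the map $g\mapsto v_N[0]$ has operator norm $O(N^{\rho-s-d/2})$ from $\ell^2$ to $\mathcal H^\rho$. Sobolev embedding and Lemma 2 give
$$|\nabla^jv_N(t,x)|\lesssim N^{j+d/2-\rho+}\,N^{\rho-s-d/2}\,\|g\|_{\ell^2}=N^{j-s+}\|g\|_{\ell^2},$$
with deterministic constants. Thus $\nabla^jv_N(t,x)$ is a centred Gaussian vector with standard deviation $\lesssim N^{j-s+}$. It exceeds $N^{j-s+\varepsilon}$ with conditional probability at most $C\exp(-cN^\varepsilon)$.

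Outside an event of probability $O(N^{-d})$ we have $\|g\|_{\ell^2}\le N^d$. The bound above, the linearized equation and (2.4) then show that $\nabla^jv_N$ is Lipschitz in $(t,x)$ with constant $O(N^{C_j})$. It therefore suffices to take a union bound over polynomially many points of $[0,T_{N/2}]\times\mathbb T^d$.

The failure probabilities are summable over dyadic $N$, so Borel–Cantelli gives the first claim. The second follows in the same way, using Lemma 2 with one more derivative. ∎

Interpolation now gives
$$\|v_N[t]\|_{\mathcal Y}\lesssim N^{1+\rho-s+},\qquad\|v_N[t]\|_{\mathcal H^\sigma}\lesssim N^{\sigma-s+}\quad(\sigma\ge1).\tag{2.5}$$
The same Gaussian estimate, applied directly to $f_N-f_{N/2}$, shows that $f_N\to f$ in $\mathcal Y$ almost surely.

**Lemma 4.** *Almost surely, $\sup_{t\in I_N}\|r_N[t]\|_{\mathcal H^\sigma}\lesssim N^{\sigma-\sigma_*+}$ for every $\sigma\ge\rho$.*

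*Proof.* By (2.1) and (2.5), for large $N$ the function $\tilde u=u_{N/2}+v_N$ is admissible with slightly enlarged $\mathcal K$ and $R$. It has the same datum as $u_N$.

The terms linear in $v_N$ cancel in its error $E$. Taylor's formula gives
$$|E|\lesssim|v_N|^2+|v_N||\nabla v_N|\quad\text{for (S)},$$
$$|E|\lesssim|v_N||\nabla\partial v_N|+|v_N|^2\big(1+|\nabla\partial u_{N/2}|\big)+|\partial v_N|^2\quad\text{for (W)}.$$
By Lemma 3 and (2.4), $\|E\|_\infty\lesssim N^{\ell-2s+}$. Lemma 1(b) yields
$$\|r_N[t]\|_{\mathcal H^\rho}\lesssim N^{\ell-2s+}=N^{\rho-\sigma_*+}.$$
Also $\|r_N[t]\|_{\mathcal H^m}\lesssim_mN^m$, by (2.3) and (2.5). Interpolate between these bounds with $m$ large. ∎

### 2.3 A common existence time

By (2.1), we can choose $1+d/2<\sigma<\sigma_*$ in Lemma 4. The remainders are then summable in a space above the classical threshold. Together with (2.5), this gives $c>0$ such that almost surely
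$$\sup_{t\in I_N}\|(u_N-u_{N/2})[t]\|_{\mathcal Y}\le N^{-c}\quad\text{for all large }N.\tag{2.6}$$
This holds simultaneously for all integers $R$ and all $\mathcal K$ in a countable compact exhaustion of $\mathcal O$.

Fix such a sample, with $u(0)$ valued in $\mathcal O$. Choose $\mathcal K$, $R$ and $\delta>0$ so that every state within $4\delta$ of $f$ in $\mathcal Y$ satisfies the admissibility bounds. Choose $N_0$ so that (2.6) holds and $\|f_N-f\|_{\mathcal Y}<\delta$ for $N\ge N_0$, and so that $\sum_{N>N_0}N^{-c}<\delta$. Finally, choose $T\in(0,1]$ with $\|u_{N_0}[t]-f\|_{\mathcal Y}<2\delta$ on $[0,T]$.

Then $T_{N_0}\ge T$. Suppose $T_L\ge T$ for $N_0\le L<N$. Summing (2.6) gives
$$\|u_N[t]-f\|_{\mathcal Y}<3\delta\quad\text{on }[0,\min(T,T_N)].$$
If $T_N<T$, the solution would continue admissibly past $T_N$, a contradiction. Hence $T_N\ge T$ for all $N\ge N_0$.

By (2.6), $u_N$ converges in $C([0,T];\mathcal Y)$. By (2.5) and Lemma 4, it also converges in $C([0,T];\mathcal H^\sigma)$ for $\sigma<s$. We pass to the limit uniformly in (S), which also gives convergence of $\partial_tu_N$. In (W) we pass to the limit in distributions, since $a(u_N)$ and $b(u_N)$ converge in $C^1$. This proves Theorem 1. ∎

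## 3. Proof of Theorem 2

For data in $H^\infty$, (1.2) has a local $H^\infty$ solution that depends smoothly on the data and continues while it is bounded. Unitarity of $e^{t\mathcal L}$, Moser's inequality and Gronwall's inequality give, for $t\le1$,
$$\|u(t)\|_{H^m}\lesssim\|u(0)\|_{H^m},\qquad\|u(t)-\tilde u(t)\|_2\lesssim\|u(0)-\tilde u(0)\|_2.\tag{3.1}$$
The constants depend on the solutions only through their $L^\infty$ bounds. The second estimate holds for all bounded mild $L^2$ solutions, which proves uniqueness.

### 3.1 Reduction to an estimate for one increment

Let $h_L$ be the part of (1.3) with $L/2<|k|\le L$, and let $h_1$ be the part with $|k|\le1$. By (1.5) and Bernstein's inequality on balls of radius $C_0$, we have $\mathbb E\|h_L\|_q^q\lesssim_qL^{-sq}$ for $2\le q<\infty$. Also $\|h_L\|_\infty\lesssim L^{d/q}\|h_L\|_q$. Taking $q>2d/s$ and using (1.3), we obtain almost surely
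$$\sum_LL^{2s}\|h_L\|_2^2<\infty,\qquad\sup_LL^{s/2}\|h_L\|_\infty<\infty.\tag{3.2}$$

For a sequence $\theta=(\theta_L)$ in $[0,1]$, let $u_N^\theta$ be the solution with datum $\sum_{L\le N}\theta_Lh_L$. Put
$$X_N^\theta=u_N^\theta-u_{N/2}^\theta,\qquad u_{1/2}^\theta=0.$$
Fix an integer $R\geq1$. For $t\in[0,1]$, let $\mathcal E_N(t)$ be the event that, for all $L\le N$ and all $\theta$, the solution $u_L^\theta$ exists on $[0,t]$ and
$$\|h_L\|_2\le RL^{-s},\qquad\|X_L^\theta\|_{L^\infty([0,t]\times M)}\le RL^{-s/2}.$$
These events decrease in $t$. On $\mathcal E_N(t)$, (3.1) gives the following bounds on $[0,t]$, with deterministic constants:
$$\|u_N^\theta\|_\infty\lesssim1,\qquad\|u_N^\theta\|_{H^m}\lesssim_mN^m,\qquad\|X_N^\theta\|_2\lesssim N^{-s}.\tag{3.3}$$

**Proposition 5.** *Let $0<\varepsilon<1$. There is $c>0$ such that, for large $N$, the following holds outside an event of probability $O(N^{-c})$. For all $t\in[0,1]$ and all $\theta$,*
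$$\mathcal E_N(t)\ \Longrightarrow\ \|X_N^\theta(t)\|_\infty\le N^{-s+5\varepsilon}.$$

*Proof of Theorem 2 from Proposition 5.* By Borel–Cantelli, almost surely, for each integer $R$ and rational $\varepsilon$, the implication holds for all large $N$.

By (3.2), choose $R$ so that $\|h_L\|_2<RL^{-s}$ and $\|h_L\|_\infty<RL^{-s/2}$ for every $L$. Take $5\varepsilon<s/2$, and let the implication hold for $N>N_0$. By local theory and compactness in $\theta$, $\mathcal E_{N_0}(T)$ holds for some $T\in(0,1]$.

Suppose $N>N_0$ and $\mathcal E_{N/2}(T)$ holds. Let $\tau$ be the supremum of the times $t\le T$ for which $\mathcal E_N(t)$ holds. By the continuation criterion, $\mathcal E_N(\tau)$ holds. Proposition 5 strictly improves the bound on $X_N^\theta$ up to time $\tau$. Continuous dependence and compactness in $\theta$ then force $\tau=T$. By induction, $\mathcal E_N(T)$ holds for all $N$.

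Take $\theta\equiv1$. Proposition 5, (3.3) and (1.4) show that $\sum_NX_N$ converges in $C([0,T];C^\sigma)$ for $\sigma<s$.

For convergence in $H^s$, fix an integer $m>s$ and apply the Littlewood–Paley inequality
$$\Big\|\sum X_N\Big\|_{H^s}^2\lesssim\sum\Big(N^{2s}\|X_N\|_2^2+N^{2(s-m)}\|X_N\|_{H^m}^2\Big)$$
to tails of the series. By (3.1), $\|X_N\|_2\lesssim\|h_N\|_2$ and $\|X_N\|_{H^m}\lesssim\sum_{L\le N}L^m\|h_L\|_2$. By (3.2), the tails tend to zero uniformly in $t$. The limit satisfies Duhamel's formula. ∎

It remains to prove Proposition 5. Set
$$\delta=\frac{\varepsilon}{d(d+1)},\qquad K=\text{the largest dyadic integer}\le N^\delta.$$
Let $\mathbb P'$ and $\mathbb E'$ denote conditioning on $(g_k)_{|k|\le K}$. In the next two lemmas $t$ and $\theta$ are fixed, and all constants are uniform in them.

### 3.2 Approximation by a polynomial of bounded degree

For $N'\in\{N/2,N\}$, let $U_\lambda$ be the solution with datum
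$$\sum_{L\le K}\theta_Lh_L+\lambda h,\qquad h=\sum_{K<L\le N'}\theta_Lh_L.$$
Its derivatives $w_j=\partial_\lambda^jU_\lambda$ satisfy
$$\partial_tw_j=\mathcal Lw_j+F'(U_\lambda)w_j+\sum_{r\ge2}\ \sum_{\substack{j_1+\dots+j_r=j\\ j_i\ge1}}c_{j_1,\dots,j_r}F^{(r)}(U_\lambda)[w_{j_1},\dots,w_{j_r}],\tag{3.4}$$
with $w_1(0)=h$ and $w_j(0)=0$ for $j\ge2$. Define
$$\Pi_{N'}=\sum_{j=1}^J\frac{w_j(t)|_{\lambda=0}}{j!},\qquad Z=\Pi_N-\Pi_{N/2}.$$
At $\lambda=0$, the coefficients in (3.4) depend only on $U_0=u_K^\theta$. So whenever $U_0$ exists on $[0,t]$, the function $Z$ is defined for **all** values of $(g_k)_{K<|k|\le N}$. It is a polynomial of degree at most $J$ in their real and imaginary parts.

**Lemma 6.** *There is $J=J(d,s,\varepsilon)$ such that, on $\mathcal E_N(t)$,*
$$\|X_N^\theta(t)-Z\|_{L^2\cap L^\infty}\lesssim N^{-s}.$$

*Proof.* For $0\le\lambda\le1$, $U_\lambda$ is one of the solutions in the definition of $\mathcal E_N(t)$. Hence, on $[0,t]$,
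$$\|U_\lambda\|_\infty\lesssim1,\qquad\|U_\lambda-U_0\|_\infty\lesssim K^{-s/2}\lesssim N^{-\gamma},\qquad\gamma=\delta s/2.$$

Treat $\lambda$ as an extra space variable, and use the norms
$$\|U\|_{(m)}^2=\sum_{j+|\alpha|\le m}N^{-2|\alpha|}\|\partial_\lambda^j\partial_x^\alpha U\|_{L^2([0,1]\times M)}^2.$$
They are preserved by $e^{t\mathcal L}$, and the datum has norm $O_m(1)$. Moser's inequality gives $\|F(U)\|_{(m)}\lesssim_m\|U\|_{(m)}$ uniformly in $N$; to see the uniformity, rescale $x$ by $N$ and sum over cubes of fixed size.

Gronwall's inequality therefore gives $\|U\|_{(m)}\lesssim_m1$ for every $m$. By Sobolev embedding, uniformly in $\lambda$,
$$\|w_j\|_\infty\lesssim\|w_j\|_{H^d}\lesssim_jN^d.\tag{3.5}$$
The exponent in (3.5) does not depend on $j$. Apply the first inequality in (1.4), in the variable $\lambda$, to $U_\lambda-U_0$ with $m$ large. This gives
$$\|w_j\|_\infty\lesssim_jN^{-\gamma/2}\qquad(j\ge1).\tag{3.6}$$

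We claim that
$$\|w_j\|_2\lesssim_jN^{-(\gamma/2)\log_2j}.\tag{3.7}$$
For $j=1$ this is the energy estimate. For $j\ge2$, consider a product of $r$ factors in (3.4). One factor has index at least $j/r$, and we bound it in $L^2$ by induction. We bound the other $r-1$ factors by (3.6). Since
$$\log_2(j/r)+(r-1)\ge\log_2j\qquad(r\geq 2),$$
the energy estimate for (3.4) proves (3.7).

By (3.5), (3.7) and the second inequality in (1.4), we have $\|w_{J+1}\|_{L^2\cap L^\infty}\lesssim N^{-s}$ once $J$ is large enough. Apply Taylor's formula on $0\le\lambda\le1$ for both values of $N'$, and subtract. ∎

### 3.3 The conditional variance cannot concentrate

**Lemma 7.** *Suppose $\mathbb P'(\mathcal E_N(t))>0$, and let $\nu(x)=\mathbb E'|Z(x)|^2$. Then*
$$\|\nu\|_\infty\lesssim N^{2\varepsilon}\|\nu\|_1+N^{-2s}.$$

*Proof.* The hypothesis implies that the low modes satisfy $\mathcal E_K(t)$. Put $\Lambda=K^{d+1}\le N$. By (3.3) at scale $K$, $U_0$ is bounded and
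$$\|\nabla^jU_0\|_\infty\lesssim K^{j+d}\le\Lambda^j\qquad(j\ge1).$$
Thus
$$\|\nabla^j(F^{(r)}(U_0))\|_\infty\lesssim_{j,r}\Lambda^j\qquad(j\ge0).\tag{3.8}$$

For $y\in\mathbb T^d$, replace $g_k$ by $e^{ik\cdot y}g_k$ for all $|k|>K$. This preserves the conditional law. Denote the resulting functions by $h(x,y)$, $w_j(t,x,y)$ and $Z(x,y)$, with $w_j$ taken at $\lambda=0$.

Let $D=\nabla_x-\nabla_y$. It acts on $\phi_k(x)e^{ik\cdot y}$ as $\nabla_x-ik$, whose symbol is bounded by $C_0$ on the Fourier support of $\phi_k$. Define
$$[w]_m=\sup_y\sum_{|\alpha|\le m}\ \sum_{|\beta|\le d}\Lambda^{-|\alpha|}N^{-|\beta|}\|D^\alpha\partial_x^\beta w(\cdot,y)\|_2.$$
These norms have four properties.

- $[h]_m\lesssim_m\Gamma$, where $\Gamma=1+\sum_{K<|k|\le N}|g_k|$.
- The group $e^{t\mathcal L}$ preserves them, because it commutes with $D$ and $\partial_x$.
- Multiplication by $F^{(r)}(U_0)$ has norm $O_{m,r}(1)$, by (3.8) and $\Lambda\le N$.
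- $[ww']_m\lesssim_mN^{d/2}[w]_m[w']_m$, by Leibniz' rule and the rescaled algebra property of $H^d$.

Induction on $j$ in (3.4), with Gronwall's inequality, gives $[w_j]_m\lesssim_{j,m}(N^{d/2}\Gamma)^j$. Therefore
$$\mathbb E'[Z]_m^2\lesssim_mN^{3dJ},$$
with an exponent independent of $m$.

For every $y$ we have $\nu(x)=\mathbb E'|Z(x,y)|^2$. Since the left side does not depend on $y$,
$$\partial_x^\alpha\nu=\mathbb E'D^\alpha|Z|^2.$$
Leibniz' rule and Cauchy–Schwarz give $\|\partial^\alpha\nu\|_1\lesssim_\alpha\Lambda^{|\alpha|}N^{3dJ}$. Hence
$$|\widehat\nu(\xi)|\lesssim_m\min\big(\|\nu\|_1,\ (\Lambda/|\xi|)^mN^{3dJ}\big).$$
Splitting the Fourier inversion formula at $|\xi|=\Lambda^2$, we obtain
$$\|\nu\|_\infty\lesssim_m\Lambda^{2d}\|\nu\|_1+\Lambda^{2d-m}N^{3dJ}.$$
Since $\Lambda\simeq N^{\varepsilon/d}$, the lemma follows by taking $m$ large. ∎

### 3.4 Proof of Proposition 5

**Step 1: discretization.** On $\mathcal E_N(t)$, (3.3) and the polynomial growth of $\mathcal L$ give $\|\nabla_{t,x}X_N^\theta\|_\infty\lesssim N^{C_1}$ on $[0,t]$, for some $C_1$. By (3.1), (3.3) and (1.4),
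$$\|X_N^\theta-X_N^{\theta'}\|_\infty\lesssim N^{d/2}\max_L|\theta_L-\theta'_L|^{1/2}.$$
It therefore suffices to prove the bound $O(N^{-s+4\varepsilon})$ for $(t,\theta)$ in a grid of mesh $N^{-C_2}$, with $C_2$ large. Times are rounded down, which preserves $\mathcal E_N(t)$. There are $O(\log N)$ parameters, so the grid has $\exp(O(\log^2N))$ points.

**Step 2: removing events of small conditional probability.** Put
$$\eta=N^{-\varepsilon/J},\qquad p_t=\mathbb P'(\mathcal E_N(t)).$$
Discard the event that, for some grid time $t$, both $\mathcal E_N(t)$ and $p_t<\eta$ hold.

For fixed low modes, the events $\mathcal E_N(t)$ are nested. The discarded event is therefore either empty or equal to $\mathcal E_N(t_*)$, where $t_*$ is the first grid time with $p_{t_*}<\eta$. Its probability is at most $\eta$.

**Step 3: bounding the variance.** Fix a grid point $(t,\theta)$ and low modes with $p_t\ge\eta$. By (3.3) and Lemma 6, $\|Z\|_2^2\le CN^{-2s}$ on $\mathcal E_N(t)$. This inequality thus has conditional probability at least $\eta$.

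Apply (1.6) to $\|Z\|_2^2$, which is a polynomial of degree at most $2J$. We get
$$\|\nu\|_1=\mathbb E'\|Z\|_2^2\lesssim\eta^{-2J}N^{-2s}=N^{-2s+2\varepsilon}.$$
Lemma 7 now gives $\|\nu\|_\infty\lesssim N^{-2s+4\varepsilon}$.

**Step 4: large deviations.** Take $q=(\log N)^2$. By (1.5),
$$\mathbb E'\|Z\|_q^q\le q^{Jq/2}\int\nu^{q/2}\le\big(Cq^{J/2}N^{-s+2\varepsilon}\big)^q.$$
For large $N$, Markov's inequality yields
$$\mathbb P'\big(\|Z\|_q>N^{-s+4\varepsilon}\big)\le N^{-\varepsilon q}=\exp(-\varepsilon\log^3N).$$
Take a union bound over the grid and use Lemma 6. Outside an event of total probability at most $2\eta$, we have
$$\|X_N^\theta(t)\|_q\lesssim N^{-s+4\varepsilon}$$
at every grid point where $\mathcal E_N(t)$ holds.

Finally, average over a ball of radius $r=N^{-C_1-s}$. Since $r^{-d/q}=O(1)$,
$$\|X_N^\theta(t)\|_\infty\lesssim r^{-d/q}\|X_N^\theta(t)\|_q+rN^{C_1}\lesssim N^{-s+4\varepsilon}.$$
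This proves Proposition 5, and with it Theorem 2. ∎
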